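# The Chow Rings of the Compactified Moduli Spaces of Abelian Fourfolds and Fivefolds

Claude

*Autonomous unpublished manuscript*

We compute the rational Chow ring of every smooth projective toroidal compactification of $\mathcal A_g$ for $g\le5$, in every characteristic. It is generated by Hodge classes and boundary classes, and its relations are exactly those detected by intersection numbers. The bound $g\le 5$ is sharp. We also give a presentation of the Chow ring of the $s$-fold universal abelian variety for $g+s\le5$.

## §0 Introduction

Let $\mathcal A_g$ be the stack of principally polarized abelian varieties of dimension $g$, let $\mathcal X_g^s$ be the $s$-fold fibre power of its universal family, and let $\tilde{\mathcal A}_g$ be a smooth projective toroidal compactification. For the Delaunay–Voronoi compactification over $\mathbb C$, the Chow ring was found by Mumford [M] for $g=2$ and by van der Geer [vdG1] for $g=3$. Hulek and Tommasi [H-T1] showed that these rings agree with the cohomology rings.

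For $g=4,5$ the known results mostly concern cohomology, see Hulek–Tommasi [H-T2] and Ji–Payne [J-P]. The closest work on Chow rings is that of Carasca and Redigolo [C-R]. They compute the Chow ring of the Prym moduli space $\mathcal R_6$. From it they deduce finite generation for the open part of $\mathcal A_5$ obtained by removing $\mathcal A_1\times\mathcal A_4$ and the Pryms of bielliptic curves. They also report work of Canning, Drakengren and Iribar López on the open stack $\mathcal A_4$.

Here we treat the complete spaces for all $g\le5$. This requires all of $\mathcal A_5$ and also the universal fourfold $\mathcal X_4$, which covers an open part of the boundary of $\tilde{\mathcal A}_5$. We show that their Chow groups are generated by correspondences from products of curves. Kimura's nilpotence theorem then reduces the problem to cohomology. The outcome is a decomposition of the diagonal, which specializes to every characteristic.

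The geometric input is the Prym map in genus $6$, as in [D-S], [F-V] and [C-R]. On the largest stratum we parametrize double covers by a Lagrangian Grassmannian. In this model a node is easy to impose, and that gives access to $\mathcal X_4$.

## §1 Preliminaries

Chow groups have rational coefficients. The ground field is $\mathbb C$ unless stated otherwise.

We take a projective cone decomposition in which each cone is generated by part of a lattice basis. For $\ell\ge3$ the level cover $\tilde{\mathcal A}_g[\ell]$ is smooth and projective over $\mathbb Z[1/\ell,\zeta_\ell]$, with simple normal crossings boundary [F-C]. The ring $CH^*(\tilde{\mathcal A}_g)$ is the part of its Chow ring invariant under $G_\ell=Sp(2g,\mathbb Z/\ell)$. Let $R^*(\tilde{\mathcal A}_g)$ be the subring of invariant polynomials in the Hodge classes $\lambda_i$ and the classes of closures of boundary strata. On $\mathcal X_g^s$ let $\theta_{ij}=\theta_{ji}$ be half the class of the Poincaré bundle on the factors $i$ and $j$.

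A stratum of torus rank $r$ in a toroidal compactification of $\mathcal X_g^s$ is a finite quotient of a torus torsor over $\mathcal X_{g-r}^{r+s}$, see [F-C, IV and VI] or [CPT]. This includes the case $s=0$.

Call a separated Deligne–Mumford stack $X$ of finite type *small* if there are a finite disjoint union $T$ of products of smooth projective curves and a class $\Gamma\in CH_*(T\times X)$ such that $\Gamma_*:CH_*(T)\to CH_*(X)$ is onto. This depends only on the reduced coarse space. It is a weakening of the Chow–Künneth generation property of Canning and Larson [C-L], and the next two lemmas adapt standard arguments.

**(1.1) Lemma.** *Such a $\Gamma$ induces a surjection $CH_*(T\times V)\to CH_*(X\times V)$ for every $V$.*

*Proof.* By localization and noetherian induction it suffices to prove surjectivity over the function field $K$ of each subvariety of $V$. By taking norms we may pass to $\overline K$. The data are defined over a countable algebraically closed field $k_0$, and $\overline K\cong\mathbb C$ over $k_0$. $\square$

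**(1.2) Lemma.**

(a) *Open substacks, proper images and products of small stacks are small. A stack stratified by finitely many small substacks is small.*

(b) *Projective bundles, affine bundles and torus torsors over a small stack are small.*

(c) *If $P\to X$ is a torsor under a linear algebraic group and $P$ is small, then $X$ is small.*

(d) *Curves, uniruled surfaces and unirational threefolds are small.*

*Proof.* Parts (a) and (b) follow from localization, proper push forward, (1.1) and the bundle formulas.

For (c), first let the group be $\mathbb G_m$. Then $CH_*(P)$ is the cokernel of a nilpotent operator $c_1$ on $CH_*(X)$. Lift $\Gamma$ to $T\times X$ and use the classes $c_1^i\Gamma$. This settles tori. In general, choose a maximal torus $T_0$ in a Borel subgroup $B_0$. Then $P/T_0\to P/B_0$ is a tower of affine bundles, so it induces isomorphisms on Chow groups, and $P/B_0\to X$ is proper and onto.

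For (d), a completion of the variety is the image of a smooth curve, of an iterated blow-up of (curve)$\times\mathbb P^1$ in points, or of an iterated blow-up of $\mathbb P^3$ in points and smooth curves. $\square$

We shall use two consequences repeatedly.

*Linear fibrations.* By this we mean the kernel of a map of vector bundles. It is small if the rank strata of the base are small. This is automatic if the base is a rational surface.

*Fixing an auxiliary object.* Suppose that $X$ carries a flat family of objects (projective schemes with sheaves and maps) that fall into finitely many isomorphism classes, with linear automorphism groups. These classes stratify $X$, and on each stratum the isomorphisms with a fixed model form a torsor. By (a) and (c) we may therefore fix the object when proving that $X$ is small. By (b) and (c), scalar ambiguities in the data are harmless.

**(1.3) Lemma.** *Let $J_g\subset\mathcal A_g$ be the closure of the Jacobian locus. The following are small: $J_4$, $J_5$, $\mathcal X_4|_{J_4}$, the $\mathcal X_h^t$ with $h\le3$ and $h+t\le5$, and the fibre powers with at most $8$ factors of the universal curves over $\mathcal M_{1,1}$, $\mathcal M_2$ and $\mathcal M_3$.*

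*Proof.* The Chow ring of $\overline{\mathcal M}_{h,n}$ has finite rank for $h=1$, $n\le10$, for $h=2$, $n\le9$, and for $3\le h\le7$, $2h+n\le14$, see [C-L]. Each listed stack is a proper image of an open substack of one of these. For $\mathcal X_h^t|_{J_h}$ use curves of compact type with $ht+1$ points and Abel–Jacobi maps. $\square$

For smooth $Y$ put $PH(Y)=\bigoplus_kW_kH^k(Y,\mathbb Q)$.

**(1.4) Lemma.** *For $h+t\le5$ the ring $PH(\mathcal X_h^t)$ is generated by the $\lambda_i$ and the $\theta_{ij}$.*

*Proof.* We apply the argument of [J-P, §§4–5] with coefficients. The cohomology of a fibre is a sum of symplectic local systems $\mathbb V_\mu$ with $\mu_1\le t$. By invariant theory its constant part is generated by the $\theta_{ij}$. The Leray spectral sequence degenerates. The lowest weight part of $H^*(\mathcal A_h,\mathbb V_\mu)$ is the image of the intersection cohomology of the Satake compactification.

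By the theorems of Looijenga, Saper–Stern and Borel–Casselman, this intersection cohomology is computed by discrete automorphic representations $\pi$ of $Sp_{2h}$ of level one with infinitesimal character $\mu+\rho=(\mu_1+h,\dots,\mu_h+1)$. Take the cuspidal support of $\pi$. Its symplectic factor transfers to a general linear group, compatibly with Satake parameters and infinitesimal characters ([CFK], as used in [J-P, §5]). Thus the parameters of $\pi$ are those of a sum of cuspidal representations of general linear groups of level one, whose infinitesimal coordinates are integers in $[-5,5]$.

Every such representation is a power of the absolute value ([Ch-L, Thm. 9.3.2], [J-P, Lemma 4.5]). So $\pi_p$ has Satake parameter $p^{\mu+\rho}$. Since $\pi_p$ is unitary, $\mu+\rho$ lies in the convex hull of the Weyl orbit of $\rho$. Hence $\mu=0$, and $\pi$ is trivial by strong approximation. The trivial representation contributes the polynomials in the $\lambda_i$. $\square$

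## §2 Ring Structure for $g\le5$

Let $k$ be an algebraically closed field of any characteristic.

**Theorem 1.** *Let $g\le5$ and let $\tilde{\mathcal A}_g$ be a smooth projective toroidal compactification over $k$. Then*
$$CH^*(\tilde{\mathcal A}_g)=R^*(\tilde{\mathcal A}_g),$$
*and the intersection pairing on this ring is perfect. The ring is independent of $k$ and isomorphic to $H^*(\tilde{\mathcal A}_g(\mathbb C),\mathbb Q)$. The Chow motive of $\tilde{\mathcal A}_g$ is a sum of Tate motives. For the Delaunay–Voronoi compactification of $\mathcal A_4$ the ranks are*
$$1,\ 3,\ 5,\ 11,\ 17,\ 19,\ 17,\ 11,\ 5,\ 3,\ 1.$$

**Theorem 2.** *For $g+s\le5$ the Chow ring of $\mathcal X_g^s$ over $k$ is the quotient of $\mathbb Q[\lambda_1,\dots,\lambda_g,\theta_{ij}]$ by the relations*
$$\Big(\sum\lambda_i\Big)\Big(\sum(-1)^i\lambda_i\Big)=1,\qquad\lambda_g=0,\qquad\Big(\sum n_in_j\theta_{ij}\Big)^{g+1}=0\quad(n\in\mathbb Z^s).$$

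Both rest on the following statement, which is proved in §§3–5.

**(2.1) Proposition.** *The stacks $\mathcal A_4$, $\mathcal X_4$ and $\mathcal A_5$ are small.*

*Proof of Theorem 1.* First let $k=\mathbb C$. The localization sequence is right exact in lowest weight. So $H^*(\tilde{\mathcal A}_g)$ is spanned by extensions, to the closures of the strata, of classes spanning their groups $PH$. For a torus torsor, $PH$ is pulled back from the base. By (1.4), only polynomials in the $\lambda_i$ and $\theta_{ij}$ occur.

On the stratum of a cone $\sigma$, the combinations of the $\theta_{ij}$ correspond to linear functions on the space of quadratic forms. Those vanishing on $\sigma$ give trivial line bundles. Those dual to the rays of $\sigma$ give the conormal bundles of the boundary divisors. On a level cover the $\theta_{ij}$ are therefore restrictions of combinations of boundary divisors. Averaging over $G_\ell$, we see that $R^*(\tilde{\mathcal A}_g)$ maps onto the cohomology.

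Let $V=\tilde{\mathcal A}_g[\ell]$ and let $e$ be the average of the graphs of the elements of $G_\ell$. By (1.2), (1.3) and (2.1) the stack $\tilde{\mathcal A}_g$ is small. By (1.1), $e$ factors as $\Gamma\circ\Gamma'$. The motive $(V,e)$ is thus a summand of a sum of twists of motives of products of curves. It is finite-dimensional, so its homologically trivial endomorphisms are nilpotent [K, Prop. 7.5].

Choose $a_i,b_i\in R^*(\tilde{\mathcal A}_g)$ giving dual bases of $H^*(V)^{G_\ell}$. Then $e-\sum a_i\times b_i$ is a homologically trivial idempotent, so
$$e=\sum a_i\times b_i\quad\text{in }CH^*(V\times V).\tag{1}$$
All terms are defined over $\overline{\mathbb Q}$, so (1) holds over that field. Choose $\ell$ prime to the characteristic of $k$. By specialization and extension of scalars, (1) holds over $k$.

Hence every invariant class $\alpha$ equals $\sum\deg(\alpha a_i)\,b_i$, and the motive is a sum of Tate motives. The $b_i$ form a basis, and the structure constants are intersection numbers, which do not depend on $k$. The ranks for $g=4$ are the Betti numbers of [H-T2, Thm. 1]. The middle one is $10+e(\mathcal A_4)$, and $e(\mathcal A_4)=9$ by [J-P, Thm. 1.1]. $\square$

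*Proof of Theorem 2.* The same argument gives (1) for a smooth projective toroidal compactification of $\mathcal X_g^s$. Now each $b_i$ either extends a polynomial in the $\lambda$'s and $\theta$'s or is supported on the boundary. So these classes generate.

The first two relations present the subring of $CH^*(\mathcal A_g)$ generated by the $\lambda_i$ [vdG2]. The last ones are pull backs of the relation $\theta^{g+1}=0$, which follows from [D-M]. They present the ring of symplectic invariants in the cohomology of a fibre [T], and this ring satisfies Poincaré duality. By [D-M], a monomial in the $\theta_{ij}$ pushes forward to zero on $\mathcal A_g$ unless it has degree $gs$. Multiplying a relation by the elements of a dual basis and pushing forward therefore shows that there are no further relations. (For this subring see also [C+].) $\square$

## §3 Reduction to Curves of Genus 6

An admissible double cover of a nodal curve $C$, branched in a reduced divisor $D$ of smooth points, is given by a torsion-free sheaf $\eta$ of rank one with an isomorphism $\eta\cong\eta^\vee(-D)$. Call a node a *branch node* if $\eta$ is not locally free there.

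Let $Z_g\subset\mathcal A_g$ be the union of $J_g$ and the locus of products. Thus $Z_4=J_4$, and $Z_5$ is the union of $J_5$ and the image of $\mathcal A_1\times\mathcal A_4$. For $g=5,6$ let $\mathcal B_g$ be the stack of Beauville's allowable covers of stable curves of genus $g$ whose Prym variety is not in $Z_{g-1}$. The Prym map $\mathcal B_g\to\mathcal A_{g-1}-Z_{g-1}$ is proper and onto ([B], [D-S]). The points $(C,\eta)$ of $\mathcal B_g$ have $D=0$ and the following properties.

- **(B1)** The cover is connected and every node is a branch node.
- **(B2)** If $C$ is reducible, each component meets the others in an even number $\ge4$ of points.
- **(B3)** If $C$ is irreducible, it has no $g^1_3$, not even one given by a torsion-free sheaf.

The first two hold because the remaining allowable covers give products or Jacobians [B, (4.11), (5.4)]. For (B3), a curve with a $g^1_3$ is a limit of trigonal curves [H-M], whose Pryms are Jacobians [R]. Explicitly, (B3) says that the normalization of $C$ in $m$ nodes has no map of degree $d$ to $\mathbb P^1$ with $d+m\le3$.

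Let $\mathcal B_6'$ parametrize covers $\tilde C'\to C'$ in $\mathcal B_5$, with involution $\iota$, together with an unordered pair $\{x,y\}$ of smooth points of $\tilde C'$ having distinct images. Glue $x$ to $y$ and $\iota x$ to $\iota y$. This gives a pair $(C,\eta)$ of genus $6$ with exactly one node at which $\eta$ is locally free, the *marked node*. Replacing $y$ by $\iota y$ defines an involution $\eta\mapsto\eta^\dagger$ of $\mathcal B_6'$. On $\mathcal B_6$ we let $\dagger$ be the identity.

**(3.1) Proposition.** *The stacks $\mathcal B_6$ and $\mathcal B_6'$ are small.*

*Proof that (3.1) implies (2.1).* Let $\tilde{\mathcal C}\to\mathcal C\xrightarrow{\pi}\mathcal B_5$ be the universal cover, and let $\mathcal C^\circ$ be the complement of the nodes. Products are taken over $\mathcal B_5$. The stack $(\mathcal C^\circ\times\mathcal C^\circ-\Delta)/S_2$ is a finite image of $\mathcal B_6'$, so it is small.

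For a cycle $\gamma$ on $\mathcal C^\circ\times\mathcal C^\circ-\Delta$ with closure $\bar\gamma$ in $\mathcal C^\circ\times\mathcal C$, put
$$\Phi(\gamma)=pr_{1*}\big(c_1(pr_2^*\omega_\pi(\Delta))\cap\bar\gamma\big).$$
The line bundle is torsion along $\Delta$ and along the nodes. So $\Phi$ is well defined on Chow groups, and it commutes with correspondences from any $T$. For $\alpha\in CH_*(\mathcal C)$ we have
$$\Phi(pr_1^*\alpha+pr_2^*\alpha)=(10+P)\alpha|_{\mathcal C^\circ},\qquad P\alpha=\pi^*\pi_*(c_1(\omega_\pi)\cap\alpha).$$
Since $P^2=8P$, the operator $10+P$ is invertible. Hence $\mathcal C^\circ$ is small. So is $\tilde{\mathcal C}^\circ$, which has the same coarse space. In the same way $\gamma\mapsto\pi_*(c_1(\omega_\pi)\cap\bar\gamma)$ shows that $\mathcal B_5$ is small. Therefore $U=\mathcal A_4-J_4$ is small. By (1.3), $\mathcal A_4$ and then $\mathcal A_5$ are small.

For even $N$ the Abel–Prym map $u(x)=N(x-\iota x)$ is a rational section of an abelian scheme over the smooth stack $\tilde{\mathcal C}$. It therefore extends to a proper map $u:\tilde{\mathcal C}\to\mathcal X_4|_U$. As $u\iota=-u$, after doubling $N$ the nodes map to the zero section. The union $Y$ of the zero section and the images of $u$ and $2u$ is thus closed and small.

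The proper map $(x,y)\mapsto u(x)+u(y)$ is onto $\mathcal X_4|_U$. Indeed, up to multiplication by $N$ and the involution $\dagger$, it is the restriction of the genus $6$ Prym map to the boundary divisor $\Delta_0'$, which dominates $\mathcal X_4/\pm1$ [FGSV]. Over the complement of $Y$ the points $x,y$ are smooth and $y\ne x,\iota x$. So this complement is a proper image of an open substack of $\mathcal B_6'$. With (1.3) it follows that $\mathcal X_4$ is small. $\square$

## §4 Special Curves

From now on $\mathcal B$ denotes either $\mathcal B_6$ or $\mathcal B_6'$. In every cover considered, all nodes are branch nodes except for at most one marked node. Each statement refers to both the marked and the unmarked case. Once the marked node is given, the requirement on the other nodes is an open condition.

**(4.1) Lemma.** *The following stacks of covers of integral nodal curves $C$ are small.*

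(i) *The stack $\mathcal H_h$, $h\ge2$, where $C$ has arithmetic genus $h$, has a map $p$ of degree $2$ to $Y=\mathbb P^1$, and $D$ consists of four ordered points.*

(ii) *The stack where $C$ has arithmetic genus $6$, has a map $p$ of degree $2$ to a smooth curve $Y$ of genus $1$, and $D=0$.*

*Proof.* We use a form of the bigonal construction. Write $p_*\mathcal O=\mathcal O\oplus N$ and $U=p_*\eta$. The pairing on $\eta$ gives a quadratic form $b:\mathrm{Sym}^2U\to N$ with cokernel $p_*\mathcal O_D$. The module structure gives a trace-free self-adjoint map $y:U\otimes N\to U$. By the spectral construction and duality for $p$, the triple $(U,b,y)$ determines the cover, and the triples that occur form an open set.

Suppose that $p$ is injective on $D$. The isotropic lines of $b$ form a smooth double cover $Y'\to Y$, whose involution we denote by a bar. Then $U$ is the direct image of a line bundle $M$ on $Y'$, and $b$ is the norm form. The maps $y$ are those of the form
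$$m\mapsto s\bar m,\qquad s\in H^0(Y',\bar M^{-2}),$$
and $C$ is the curve $y^2=s\bar s$. The sheaf $\eta$ is locally free where $y\ne0$. A marked node therefore corresponds to a point $e\in Y'$ at which $s$ has a double zero. Our stack is thus open in a linear fibration over the stack of data $(Y'\to Y,M)$ or $(Y'\to Y,M,e)$.

In case (i), $Y'$ is an elliptic curve with a level $2$ structure. As $\deg\bar M^{-2}=2h+2$, the fibration is a vector bundle. Its base is a finite image of the Legendre surface or of its fibre square. Both are rational. For the square, substitute $y_i=x_i(x_i-1)z_i$ in $y_i^2=x_i(x_i-1)(x_i-\lambda)$ and eliminate $\lambda$. The result is a conic over $\mathbb C(z_1,z_2)$ through the origin.

In case (ii), take $e$ as origin. In the unmarked case choose an origin, which is a proper base change. If $Y'$ is connected, we again have a vector bundle over a finite image of the Legendre surface. If $Y'$ is disconnected, the base consists of finitely many copies of $\mathcal X_1^2$. The rank can jump only where a coordinate is $2$-torsion, and these loci are finite images of Legendre surfaces or of curves.

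Finally suppose in (i) that $p(D)$ has at most three points. The form $b$ vanishes under each conjugate pair of points of $D$. After dividing out these zeros, $Y'$ is one or two copies of $\mathbb P^1$. So there are finitely many objects $(Y,U,b)$. When $p(D)$ has two points, this remains true if we include $e$ in the object. Fix the object. Ordering a conjugate pair amounts to choosing a line in a fibre of $U$ and requiring that $y$ preserve it. We obtain a linear fibration over a product of at most two projective lines. $\square$

**(4.2) Lemma.** *Let $\mathcal T$ be the stack of covers of integral nodal curves $C$ of arithmetic genus $5$, equipped with a map of degree $3$ to $\mathbb P^1$, with $\deg D=2$. Then $\mathcal T$ is small.*

*Proof.* The curve embeds canonically in a ruled surface $\pi:\mathbb F\to\mathbb P^1$ as a divisor of relative degree $3$. There is a canonical resolution
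$$0\to\pi^*U_1(-1)\xrightarrow{\,m\,}\pi^*U_0\to\eta(1)\to0$$
with $U_0,U_1$ of rank $3$. The transpose of $m$, twisted by a line bundle $N$ from the base, resolves $\eta^\vee(1)$. The map $\eta\to\eta^\vee$ thus amounts to an injection $j:U_0\to U_1^\vee\otimes N$ with cokernel $\pi_*\mathcal O_D$ such that $jm$ is symmetric.

We may assume that $\pi(D)\subset\{0,\infty\}$. A vector bundle on $\mathbb P^1$ with a subspace in each of these two fibres splits compatibly into line bundles. So $j$ is diagonal, and there are finitely many objects $(\mathbb F,N,j)$. Fix one. Then $m$ ranges over an open subset of a vector space, which settles the unmarked case.

A marked node is a point $x\in\mathbb F$ with a line $\mathbb Cv\subset U_{1,\pi(x)}$ such that
$$m(x)v=0,\qquad d(v^Tjmv)(x)=0.$$
Indeed, $j^Tv$ spans the kernel of $m(x)^T$, because $\eta\to\eta^\vee$ is an isomorphism near $x$. These conditions are linear in $m$. The base $\mathbb F\times_{\mathbb P^1}\mathbb P(U_1)$ is a toric fourfold whose torus comes from automorphisms of $(\mathbb F,N,j)$. The rank strata are unions of orbits, hence small. $\square$

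**(4.3) Lemma.** *The locus of reducible curves in $\mathcal B$ is small.*

*Proof.* Let a component have arithmetic genus $h$ and meet the others in $n$ branch nodes and $\epsilon\le1$ marked nodes. By (B2), $n$ is even and at least $4$. The numbers $2h-2+n+\epsilon$ are at least $2$ and add up to $10$. Hence either $h\le1$, or $n=4$ and $(h,\epsilon)$ is $(2,0)$, $(2,1)$ or $(3,0)$. In the last two cases the rest of the curve is a single smooth rational component.

Stratify by combinatorial type. Each stratum is open in a finite image of a product of moduli stacks of covers of the components, with ordered attaching points. The following factors are small.

- For a component with rational normalization we get some $\mathcal M_{0,m}$. If the marked node is a singular point of the component, put its branches at $0$ and $\infty$. Up to scaling we then get an open subset of the torus $z^2=t_1\cdots t_m$.
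- For a smooth component of genus $1$, the line bundle $\eta$ and all but one of the branch points determine the last one. We get an open substack of $\mathcal X_1^{n+\epsilon-1}$.
- For $(h,\epsilon)=(2,0)$ we get $\mathcal H_2$.

There remain the cases $(2,1)$ and $(3,0)$. The factor $\mathcal M_{0,4+\epsilon}$ of the rational component is open in the projective space of a representation of $S_4$. By (1.2b) it suffices to treat the large component with its four points unordered.

Normalize its branch nodes and call their preimages $q_i$. This gives a curve $C_0$, smooth except possibly for the marked node. The cover is given by a line bundle $M$ on $C_0$ and a section of the degree $4$ bundle $M^2(-\sum q_i)$. The stack of pointed curves $C_0$ with a line bundle $M$ is small by (1.3): represent $M$ on the normalization by a divisor, and note that the gluing at a marked node is a $\mathbb G_m$-torsor. The space of sections has constant rank, except where $C_0$ has arithmetic genus $3$ and $M^2\cong\omega$.

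This last locus is small too. For smooth $C_0$ add a level $2$ structure. The hyperelliptic curves are then parametrized by copies of $\mathcal M_{0,8}$, and the others by seven ordered points in general position in $\mathbb P^2$ [D].

For nodal $C_0$, the normalization carries a line bundle $M'$ with $M'^2=\omega(x_1+x_2)$. Its two gluings to a theta characteristic have opposite parity [H]. So the locus consists of two copies of the stack of triples (genus $2$ curve, $M'$, $x_1+x_2$). Where $M'^2\not\cong\omega^2$, this stack is open in the universal Picard variety. The rest is open in a $\mathbb P^1$-bundle over a finite image of copies of $\mathcal M_{0,6}$. $\square$

**(4.4) Proposition.** *To prove (3.1) it suffices to show the following. For every quintic del Pezzo surface $S$ with at most rational double points, the stack $\mathcal Y$ of pairs $(C,\eta)\in\mathcal B$, with $C\in|-2K_S|$ integral and disjoint from $\mathrm{Sing}\,S$, is small.*

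*Proof.* By (4.3) we may assume that $C$ is integral. We remove small closed substacks in turn.

First remove the curves whose normalization in two branch nodes is hyperelliptic. They form a finite image of an open substack of $\mathcal H_4$.

Next remove the curves whose normalization in one branch node has a $g^1_3$. By (B3) and the first step, every such pencil is a line bundle without base points. The relative scheme of pencils in the compactified Jacobian is proper. So this locus is a proper image of an open substack of $\mathcal T$.

Each remaining curve is canonically embedded in $\mathbb P^5$ and lies on six independent quadrics. By Petri's theorem for integral curves [S], these generate its ideal unless $C$ has a $g^1_3$ or is a plane quintic. Nodal quintics are already excluded, by projection from a node. For a smooth quintic, the even covers have Jacobians as Pryms, and the odd covers correspond to smooth cubic threefolds with a line whose discriminant is smooth [D-S]. The cubics containing a fixed line form a vector space. So this closed locus is small, and we remove it.

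Now add to the data a hyperplane $I'$ in the space of quadrics through $C$, whose base scheme $S$ has dimension at least $2$. This is a proper base change. It is onto, because the general curve of genus $6$ is a quadric section of a quintic del Pezzo surface.

Write $I_C=(I',q)$, and let $J$ be the prime ideal of a component of $S$ of dimension at least $2$. Then $q\notin J$ and $J\subset I_C$. Hence $J=(I')+qJ$, and so $J=(I')$. Thus $S$ is an integral quintic surface with $C=S\cap\{q=0\}$, and these surfaces form a flat family. By [N], see also [D, §8.1], there are three possibilities.

*$S$ is a projection of a quintic scroll in $\mathbb P^6$.* The surface $S$ is smooth at the smooth points of $C$. So the preimage of $C$ is a partial normalization of $C$. It is a quadric section of the scroll, of arithmetic genus $4$. Being nodal, it misses the vertex if the scroll is a cone. The ruling makes it hyperelliptic, and this has been excluded.

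*$S$ is a cone over a smooth elliptic quintic.* The nodal curve $C$ misses the vertex. To give $S$ is then the same as to give the double cover $C\to Y$ of the base curve. This closed locus is small by (4.1ii).

*$S$ is a del Pezzo surface with rational double points.* Suppose that $C$ passes through a double point, which is then a node of $C$. Projection from it puts the canonical image of the partial normalization on a cubic scroll in $\mathbb P^4$. This gives a $g^1_3$, which has been excluded. So $C$ misses $\mathrm{Sing}\,S$. There are finitely many such surfaces [D, §8.5], and we may fix $S$. $\square$

## §5 Curves on a Quintic del Pezzo Surface

Fix $S$. Its minimal resolution $\tilde S$ is obtained from $\mathbb P^2$ by four blow-ups, along a curvilinear scheme $Z$ of length $4$ not contained in a line. Let $H$ be the class of a line, $E_1,\dots,E_4$ the total exceptional divisors, and $K$ the canonical class. Put $L=-K-H$. The space $H^1(L-H)$ is one-dimensional, and a generator $\xi_0$ defines an extension
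$$0\to\mathcal O(L)\to\mathcal E_0\to\mathcal O(H)\to0.$$

We use the following result of Xie [X], which is due to Karpov and Nogin for smooth $S$. The bundle $\mathcal E_0$ descends to $S$, and there is a semiorthogonal decomposition
$$D^b(S)=\langle\mathcal O,\ \mathcal E_0,\ D^b(R)\rangle.$$
Here $R$ is a five-dimensional product of algebras $\mathbb C[x]/(x^n)$. The embedding is $M\mapsto M\otimes_R\mathcal Q$ for a vector bundle $\mathcal Q$ of rank $5$ that is flat over $R$. The pull back to $\tilde S$ of $\mathcal G=\mathcal Q(K)$ is an iterated extension of $\mathcal O(-L)$ and the four bundles $\mathcal O(E_i-H)$.

For $(C,\eta)\in\mathcal Y$ put $F=\omega_C\otimes\eta$. Then
$$\mathcal Ext^1(F,\mathcal O_S)\cong F,\qquad h^0(F)=5,\qquad h^1(F)=0,\qquad\chi(\mathcal E_0,F)=0.$$

**(5.1) Proposition.** *The open substack $\mathcal Y_0\subset\mathcal Y$ where $\mathrm{Hom}(\mathcal E_0,F)=0$ is small.*

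*Proof.* For a finite $R$-module $M$, the sheaf $M\otimes_R\mathcal G$ is a sum of kernels of endomorphisms of $\mathcal G$, so it is reflexive. It follows that $\mathcal G^\vee$ is also flat over $R$. It has no higher cohomology, so $W=H^0(\mathcal G^\vee)$ is a free $R$-module of rank $2$.

Let $(C,\eta)\in\mathcal Y_0$. The complex $[H^0(F)\otimes\mathcal O\to F]$ is right orthogonal to $\mathcal O$ and $\mathcal E_0$. By Serre duality it has the form $M\otimes_R\mathcal G$ with $M\in D^b(R)$. Its cohomology sheaves are therefore torsion-free. So $F$ is globally generated, and the complex is a vector bundle.

By full faithfulness $M$ has finite projective dimension, hence is projective. The bundle has the same first Chern class as $\mathcal G$, and the five classes $L,H-E_i$ are independent. Thus $M\cong R$. Dualizing, we find
$$F\cong F_\Lambda:=\mathrm{coker}(\Lambda\otimes\mathcal O\to\mathcal G^\vee)$$
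for a five-dimensional subspace $\Lambda\subset W$. In particular $\mathcal G^\vee$ is globally generated. Since $H^*(\mathcal G)=0$, the isomorphisms $F_\Lambda\to F_{\Lambda'}$ are the elements $r\in R^\times$ with $r\Lambda=\Lambda'$.

Choose an $R$-valued symplectic form $\langle\ ,\ \rangle$ on $W$, and a linear form $\tau$ on $R$ such that $\tau(rr')$ is nondegenerate. The kernel of $W\otimes\mathcal O\to\mathcal G^\vee$ is generically free of rank one over $R\otimes\mathcal O$. So it is Lagrangian for $\tau\langle\ ,\ \rangle$, and is thereby identified with $\mathcal G$. Hence $F_\Lambda$ is also the cokernel of $\mathcal G\to(W/\Lambda)\otimes\mathcal O$, and
$$\mathcal Ext^1(F_\Lambda,\mathcal O)=F_{\Lambda^\perp}.$$
A self-duality of $F_\Lambda$ is thus a unit $r$ with $\Lambda^\perp=r\Lambda$. Replacing $\Lambda$ by $\sqrt r\,\Lambda$ makes $r=1$. The square root is unique up to the finite group $\mu=\{r:r^2=1\}$. So in the unmarked case $\mathcal Y_0$ is open in $[LG(W)/\mu]$, where $LG$ is the Lagrangian Grassmannian. It is therefore small.

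A marked node is a smooth point $x$ of $S$ where $\Lambda\cap\mathcal G_x$ is a line $\mathbb Cy$ and $C$ is singular. Write $y=re(x)$ for a local $R\otimes\mathcal O$-basis $e$ of $\mathcal G$. The singularity condition reads
$$\tau\big(r^2\langle e,\partial e\rangle\big)=0\quad\text{for all }\partial\in T_xS.\tag{2}$$
It does not involve $\Lambda$. Let $V$ be the variety of solutions $(x,y)$ with $y\ne0$. Up to scaling $y$, our stack is open in the bundle with fibre $LG(y^\perp/y)$ over $[V/\mu]$. This bundle is the image of a tower of projective bundles, so it suffices to show that $V/\mu$ is small.

Stratify $V$ by the finitely many ideals $\mathfrak a=(r)$. Condition (2) is linear in $z=y\otimes y\in\mathfrak a^2(\mathcal G\otimes_R\mathcal G)_x$. So the pairs $(x,z)$ form an open subset of a linear fibration over a rational surface. The map $y\mapsto z$ is a torsor under the kernel of the squaring map
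$$(R/\mathrm{Ann}\,\mathfrak a)^\times\to(R/\mathrm{Ann}\,\mathfrak a^2)^\times.$$
The image of $\mu$ meets every component of this kernel. The quotient group is thus the product of a torus and a vector group, and (1.2b) applies. $\square$

The remaining covers come from contact conics. For smooth curves this describes the ramification divisor of the Prym map, see [FGSV] and [C-R].

**(5.2) Lemma.** *If $\mathrm{Hom}(\mathcal E_0,F)\ne0$, there is a nonzero $s\in H^0(\eta(H))$ whose square is the restriction of a conic.*

*Proof.* The cokernel of $H^0(\tilde S,2H)\to H^0(C,2H)$ is the line $H^1(-2L)$, dual to $\mathbb C\xi_0$. So we are asking for a zero of one quadratic form on $H^0(\eta(H))=\mathrm{Hom}(\mathcal O(L),F)$. It exists if this space has dimension at least $2$.

Otherwise $\chi(\eta(H))=1$ gives $H^1(\eta(H))=0$, and by duality $\mathrm{Hom}(\mathcal O(H),F)=0$. A nonzero map $\mathcal E_0\to F$ then restricts to a nonzero $s$ with $s\xi_0=0$. Hence $s^2\xi_0=0$ in $H^1(\omega_C)$, as required. $\square$

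Let $B$ be a divisor obtained from $H$ by subtracting an effective exceptional divisor. Consider the triples $(C,\eta,[s])$ with
$$0\ne s\in H^0(\eta(B)),\qquad s^2=a|_C,\qquad a\in H^0(\tilde S,2B).$$
They form a stack proper over $\mathcal Y$. Let $\mathcal Y_B$ be the union of its image and the translate of that image by $\dagger$. It is closed, and nonempty for only finitely many $B$.

**(5.3) Proposition.** *Every $\mathcal Y_B$ is small.*

*Proof.* By induction, the union $\mathcal Z\subset\mathcal Y_B$ of the $\mathcal Y_{B-\gamma}$, over the exceptional curves $\gamma$, is small. We work over the complement of $\mathcal Z$.

*Step 1: the divisor $a$ is reduced.* The underlying plane conic is not a double line, since the cover is generically nontrivial. Suppose that $a\ge2\gamma$ with $\gamma$ exceptional. Then $s/\gamma$ has a regular square, so it is regular at smooth points and at branch nodes. At a marked node its values on the two branches agree up to sign. It is thus a section of $\eta(B-\gamma)$ or $\eta^\dagger(B-\gamma)$, and the point lies in $\mathcal Z$.

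As $a$ is contained in the total transform of a conic, $H^1(\mathcal O_a)=0$. So $a$ is a nodal forest of smooth rational curves. The conic has multiplicity at most $2$ at each of the four centres, with equality at most once. Halving the multiplicities of its total transform and rounding down gives
$$B=H-\sum_{i\in J}E_i,\quad|J|\le2,\qquad A:=-K-B=2H-\sum_{i\notin J}E_i.$$
By Riemann–Roch, $B$ is effective. The system $|A|$ consists of the conics through a subscheme of $Z$ of length $4-|J|$, and $H^1(A)=0$. It is a pencil if $J=\emptyset$ and defines a birational map otherwise.

*Step 2: the equation $f$ of $C$ is a square on $a$.* The order of $a|_C=s^2$ is odd on both branches at a branch node and even elsewhere. So all local intersection numbers of $C$ and $a$ are even. Thus $f|_a$ can have odd order only at nodes of $a$, and then on both branches. Each component of $a$ contains an even number of such nodes. In a forest this forces there to be none. Matching signs along the forest, we get $f|_a=\beta^2$ with $\beta\in H^0(a,-K)$.

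Let $\xi\in H^1(A-B)$ be the obstruction to extending $\beta$ to $\tilde S$. Riemann–Roch gives
$$h^1(A-B)=h^0(-K-a)+1-|J|.$$
For $|J|=0,1$ the divisor $-K-a$ has anticanonical degree $-1,1$ respectively. So $h^0(-K-a)\le|J|$ and $h^1(A-B)\le1$.

For $|J|=2$ the image of $a$ in $S\subset\mathbb P^5$ has degree $2$, and again $h^1(A-B)\le1$ unless this image lies in a plane. In that exceptional case the image is a reduced conic, since $S$ is cut out by quadrics. On it $f$ is the square of a linear form, so we can and do require $\xi=0$. In all cases there are at most two classes $\xi$ up to scaling.

*Step 3: a symmetric resolution.* Let $0\to\mathcal O(A)\to\mathcal E\to\mathcal O(B)\to0$ have class $\xi$. Lift $\beta$ locally to $b_i$ and write $f=b_i^2-ac_i$. The matrices
$$\begin{pmatrix}c_i&b_i\\ b_i&a\end{pmatrix}$$
glue to a section $Q$ of $\mathrm{Sym}^2\mathcal E$. Conversely, the extension and $Q$ determine $(f,a,\beta)$.

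The cokernel of $Q:\mathcal E^\vee\to\mathcal E$ is self-dual. Write it as $\omega_C\otimes\eta_Q$. The subbundle $\mathcal O(A)$ gives a section of $\eta_Q(B)$ whose square is a nonzero multiple of $a$. So $\eta_Q$ and $\eta$ define the same extension of function fields, and $\eta_Q$ is $\eta$ or $\eta^\dagger$.

Since $a$ is reduced, the space of triples $(f,a,\beta)$ is finite over that of pairs $(f,a)$. Hence $(f,a,\beta)\mapsto(C,\eta_Q)$ is proper over $\mathcal Y-\mathcal Z$, modulo scalars. Its image and the translate by $\dagger$ cover $\mathcal Y_B-\mathcal Z$. It now suffices to fix the extension $\mathcal E$ and show that the space of sections $Q$ that occur is small. In the unmarked case it is open in $H^0(\mathrm{Sym}^2\mathcal E)$.

*Step 4: the marked node.* View $Q$ as a section of $\mathcal O(2)$ on the rational threefold $\mathbb P(\mathcal E)$. At a marked node $Q$ has corank one, and its kernel is a singular point of the divisor $Q=0$. So our space is open in a linear fibration over $\mathbb P(\mathcal E)$.

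By (1.2d), a component of a rank stratum is small unless, possibly, it is a surface dominating $\tilde S$. We show that such surfaces are rational. The rank has its generic value wherever $H^0(\mathcal O(1))$ generates $1$-jets. Over the generic point of $\tilde S$ write the sections of $\mathcal O(1)$ as $n+mw$, with $w$ an affine fibre coordinate. Those with $m=0$ form $H^0(A)$, and every $m\in H^0(B)$ occurs because $H^1(A)=0$.

If $J\ne\emptyset$, then $H^0(A)$ and one section with $m\ne0$ generate $1$-jets for every $w\ne\infty$. If $J=\emptyset$, normalize a basis of $H^0(A)$ to be $1,t$, and take a nonzero derivation $\partial$ with $\partial t=0$. Since $|H|$ is birational, there are two sections with $m_1\partial m_2\ne m_2\partial m_1$. Together with $1,t$ they generate $1$-jets unless $w=\infty$ or
$$m_1(\partial n_2+w\,\partial m_2)=m_2(\partial n_1+w\,\partial m_1).$$
This equation has a single solution $w$. So every surface in question is birational to $\tilde S$. $\square$

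By (5.2) the complement of $\mathcal Y_H$ is open in $\mathcal Y_0$. Hence $\mathcal Y$ is small. By (4.4) this proves (3.1), and with it (2.1) and Theorems 1 and 2.

## §6 Concluding Remarks

Every admissible cone decomposition has a smooth projective refinement. For $g\le5$ the Chow groups of an arbitrary toroidal compactification therefore have finite rank, and they are spanned by images of Hodge and boundary classes. This applies to the singular perfect cone and Delaunay–Voronoi compactifications of $\mathcal A_5$.

Theorem 1 does not extend to larger $g$. Over $\mathbb C$, Canning, Oprea and Pandharipande [COP] show that $[\mathcal A_1\times\mathcal A_5]\in CH^5(\mathcal A_6)$ is not a polynomial in the $\lambda_i$. So $R^*(\tilde{\mathcal A}_6)$ is a proper subring of the Chow ring. For $g\ge7$ the cohomology of $\tilde{\mathcal A}_g$ is not of Tate type, by [CPT], which relies on Arthur's classification.

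The cohomology of $\tilde{\mathcal A}_6$ is still of Tate type [CPT], so one expects its cycle class map to be an isomorphism. We have not proved this. The method above would require $\mathcal X_4^2$, $\mathcal X_5$ and $\mathcal A_6$ to be small, and the Prym map does not dominate $\mathcal A_6$.
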